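\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[height=9in,width=6.5in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\notion}[1]{\textbf{\textit{#1}}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\F}{\mathfrak{F}}
\newcommand{\past}{\mathfrak{P}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\arr}{\mathsf{a}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\FUSF}{\textnormal{FUSF}}
\newcommand{\WUSF}{\textnormal{WUSF}}
\DeclareMathOperator{\br}{br}
\DeclareMathOperator{\Sh}{Sh}

\begin{document}
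\title{Branching numbers and weights of free uniform\\ spanning forests on nonunimodular transitive graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the free uniform spanning forest of a transitive graph without assuming unimodularity. Almost surely all its trees have the same branching number. This number equals their exponential growth rate and is at least the expected degree minus one, a bound attained on regular trees. In particular it exceeds one whenever the free and wired forests differ, as conjectured by Tang.

We also prove that the free forest has one or infinitely many trees, that heavy and light trees never coexist, and that the trees are indistinguishable exactly when they are heavy. These results settle the remaining cases of Questions 15.6 and 15.8 of Benjamini, Lyons, Peres and Schramm. For free products with an edge we give an exact criterion for heaviness.
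\end{abstract}

\section{Introduction}\label{sec:intro}

Throughout, $G=(V,E)$ is an infinite, connected, locally finite simple graph, and $\Gamma$ is a closed group of automorphisms acting transitively on $V$. Edges may carry $\Gamma$-invariant positive conductances. Uniform spanning trees of an exhaustion of $G$ converge to the free uniform spanning forest (FUSF) under free boundary conditions, and to the wired one (WUSF) under wired boundary conditions; see \cite{BLPS} and \cite[Chapter 10]{LP}.

The \notion{weight} $m(x)$ of a vertex is the left Haar measure of its stabilizer in $\Gamma$. When $m$ is not constant, $(G,\Gamma)$ is a \notion{nonunimodular transitive pair}. A tree $T\subset G$ is \notion{light} if $m(T):=\sum_{x\in T}m(x)$ is finite, and \notion{heavy} otherwise.

Tang \cite[Theorem 1.1]{Tang} proved that all trees of the WUSF of a nonunimodular transitive pair are light. He conjectured that if $\FUSF\neq\WUSF$, then all trees of the FUSF are heavy and have branching number greater than one \cite[Conjecture 1.2]{Tang}. His Theorem 1.3 treats two families, grandparent graphs and free products with an edge. Pete and Tim\'ar \cite{PT} disproved the heaviness part of the conjecture by an example in which some trees are light. Our first theorem proves the branching number part on every transitive graph, with a sharp lower bound.

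Let $T_x$ be the tree of $x$ in the FUSF, and let $\bar d$ be the expected degree of $x$ in $T_x$. Let $s_n$ be the expected number of vertices at distance $n$ from $x$ in $T_x$. We will see that $\mu:=\lim_n s_n^{1/n}$ exists. Write $\br(T)$ for the branching number of a tree $T$, and $B_T(x,n)$ for its intrinsic balls.

\begin{theorem}\label{thm:branching}
Let $G$ be transitive. Almost surely, for every vertex $x$,
\[
\br(T_x)=\lim_{n\to\infty}|B_{T_x}(x,n)|^{1/n}=\mu\ \geq\ \bar d-1 .
\]
Moreover, $\mu>1$ if and only if $\FUSF\neq\WUSF$. In that case every tree of the $\FUSF$ is almost surely transient and has uncountably many ends.
\end{theorem}

Equality $\mu=\bar d-1$ holds on every regular tree. The assertion about ends answers Question 15.8 of Benjamini, Lyons, Peres and Schramm \cite{BLPS}. Their Question 15.6 asks whether the number of trees must be $1$ or $\infty$. Hutchcroft and Nachmias \cite{HN} and Tim\'ar \cite{Timar18} answered both questions for unimodular graphs. Li and Yu \cite{LY} recently showed that the number of trees is deterministic on every network, and they record the nonunimodular case of Question 15.6 as open.

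\begin{theorem}\label{thm:number}
Let $(G,\Gamma)$ be a nonunimodular transitive pair. Either the $\FUSF$ is almost surely connected, or it almost surely has infinitely many trees and $\inf_y\PP[y\in T_x]=0$.
\end{theorem}

We next turn to weights. Call the trees \notion{indistinguishable} if, for every $\Gamma$-invariant Borel set $\B$ of subtrees of $G$, almost surely either all of the trees or none of them belong to $\B$. This holds on unimodular graphs \cite{HN,Timar18}, and the nonunimodular case is raised at the end of \cite[Section 6]{Tang}.

\begin{theorem}\label{thm:weights}
For the $\FUSF$ of a nonunimodular transitive pair, exactly one of the following holds.
\begin{enumerate}
\item Almost surely every tree is heavy, and the trees are indistinguishable.
\item Almost surely every tree is light, and the trees are not indistinguishable.
\end{enumerate}
\end{theorem}

For Bernoulli percolation, H\"aggstr\"om, Peres and Schonmann \cite{HPS} proved that heavy and light infinite clusters do not coexist, and Tang \cite{Tang19} proved that heavy clusters are indistinguishable.

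\begin{remark}
For free products with an edge, Proposition \ref{prop:freeproduct} determines which alternative of Theorem \ref{thm:weights} holds. The light one does occur, so the heaviness assertion for free products in \cite[Theorem 1.3]{Tang} needs an additional hypothesis; see Remark \ref{rem:correction}.
\end{remark}

Section \ref{sec:prelim} collects the known results that we use. In Section \ref{sec:growth} we prove a Moore bound for uniform spanning trees, which gives $\mu\ge\bar d-1$, and show that $\br(T_x)$ is close to $\mu$ with positive probability. Section \ref{sec:robust} contains a zero--one law that passes from some trees to all trees, and the proofs of Theorems \ref{thm:branching} and \ref{thm:number}. It uses the update operation of \cite{H16,HN}. The observation that replaces unimodularity is that an update enlarges a tree while preserving its law up to translation. Section \ref{sec:weights} proves Theorem \ref{thm:weights}, and Section \ref{sec:free} treats free products.

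\section{Preliminaries}\label{sec:prelim}

\subsection{Uniform spanning trees and forests}

Write $c(e)$ for the conductance of an edge, and put
\[
\En(g,h)=\sum_{uv}c(uv)\bigl(g(u)-g(v)\bigr)\bigl(h(u)-h(v)\bigr),\qquad \En(h)=\En(h,h),
\]
the sum being over unoriented edges. Let $t$ be the uniform spanning tree of a finite connected network, each tree being weighted by the product of its conductances. Let $S$ be a subtree of the network, and let $e$ be an edge from $S$ to a vertex $y\notin S$. Let $h$ equal $0$ on $S$, equal $1$ at $y$, and be harmonic elsewhere. For every edge $uv$ and every vertex $z$,
\begin{align}
\PP[e\in t\mid S\subset t]&=\frac{c(e)}{\En(h)},\label{eq:kirchhoff}\\
\PP[uv\in t\mid S\cup e\subset t]-\PP[uv\in t\mid S\subset t]&=\one_{\{uv=e\}}-\frac{c(uv)(h(u)-h(v))^2}{\En(h)},\label{eq:transfer}\\
\PP[\text{the path in $t$ from $z$ to $S$ uses }e\mid S\cup e\subset t]&=h(z).\label{eq:wilson}
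\end{align}
The first two identities are Kirchhoff's formula and the transfer-current theorem in the network with $S$ contracted. The third follows from Wilson's algorithm rooted at $S\cup e$. See \cite[Sections 4.1 and 4.2]{LP}.

Fix an exhaustion $(G_n)$ of $G$ by finite connected induced subgraphs, and let $\F$ be a sample of the FUSF. For a finite set of edges $A$, put $w(A)=\PP[A\subset\F]$. By Kirchhoff's formula and Rayleigh monotonicity, $\PP[e\in t\mid A\subset t]$ decreases as the set $A\not\ni e$ grows. Adding edges one at a time and passing to the limit gives
\begin{equation}\label{eq:negative}
w(A\cup A')\,w(A\cap A')\le w(A)\,w(A').
\end{equation}

Let $P$ be the transition matrix of the network random walk on $G$. It is symmetric by transitivity. The right side of \eqref{eq:kirchhoff} is at least $c(e)/\sum_z c(yz)$, so $w(\gamma)>0$ for every finite self-avoiding path $\gamma$. We also need the following facts.
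\begin{enumerate}
\item[(F1)] The FUSF is $\Gamma$-invariant and tail trivial \cite[Theorem 8.3]{BLPS}, hence $\Gamma$-ergodic. All its trees are infinite.
\item[(F2)] The WUSF of a transitive network has expected degree $2$ \cite[Theorem 6.4]{BLPS} and is stochastically dominated by the FUSF. Hence $\bar d\geq2$, with equality if and only if $\FUSF=\WUSF$. The two forests agree on recurrent networks \cite[Section 5]{BLPS}.
\item[(F3)] For bounded conductances, all trees of the WUSF are recurrent \cite{Morris}.
\item[(F4)] An infinite locally finite tree satisfies $1\le \br(T)=1/p_c(T)\le\liminf_n|B_T(x,n)|^{1/n}$. If $\br(T)>1$, then $T$ is transient and has uncountably many ends \cite{Lyons90}.
\end{enumerate}

\subsection{The tilted mass-transport principle}

The modular function $\Delta(x,y)=m(y)/m(x)$ is invariant under the diagonal action of $\Gamma$. The \notion{tilted mass-transport principle} (TMTP) says that every diagonally invariant $f:V^2\to[0,\infty]$ satisfies
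\begin{equation}\label{eq:TMTP}
\sum_y f(x,y)=\sum_y f(y,x)\Delta(x,y);
\end{equation}
see \cite[Section 8.2]{LP}. For a nonunimodular transitive pair, Lemmas 4.1 and 4.4 of \cite{Tang}, whose proofs allow conductances, state that
\[
\rho:=\sum_yP(x,y)\Delta(x,y)^{1/2}<1
\quad\text{and}\quad
\WUSF[y\in T_x]\le\sum_{n\ge0}(n+1)P^n(x,y).
\]
Consequently
\begin{equation}\label{eq:wired}
\sum_y\WUSF[y\in T_x]\,\Delta(x,y)^{1/2}\le(1-\rho)^{-2}.
\end{equation}
Thus the trees of the WUSF are light. Since $m$ is unbounded, there are infinitely many of them, and $\inf_y\WUSF[y\in T_x]=0$.

\section{The growth of trees in FUSF}\label{sec:growth}

In this section paths are self-avoiding and start at a fixed vertex $x$. A path $\gamma$ has length $|\gamma|$ and last vertex $\gamma^+$. We write $\gamma\le\eta$ if $\gamma$ is an initial segment of $\eta$.

\subsection{A Moore bound}

Alon, Hoory and Linial \cite{AHL} bounded the growth of a finite graph in terms of its average degree, using the stationarity of nonbacktracking walk. That stationarity is lost without unimodularity. We use instead the following inequality, which needs no symmetry.

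\begin{proposition}\label{prop:moore}
Let $t$ be the uniform spanning tree of a finite connected network, and put $d(y)=\EE[\deg_t y]$. For every vertex $x$ and every $n\ge0$,
\[
\EE\Big[\sum_{y\in B_t(x,n)}\bigl(\deg_t y-d(y)\bigr)\Big]\ge0 .
\]
\end{proposition}

\begin{proof}
In this proof $w(\gamma)=\PP[\gamma\subset t]$. For $|\gamma|\geq1$, let $\gamma^-$ be the initial segment of length $|\gamma|-1$, and set
\[
\delta_\gamma(y)=\EE[\deg_t y\mid\gamma\subset t]-\EE[\deg_t y\mid\gamma^-\subset t].
\]
By telescoping, the expectation in the statement equals
\begin{equation}\label{eq:telescope}
\sum_{|\eta|\le n}w(\eta)\bigl(\EE[\deg_t\eta^+\mid\eta\subset t]-d(\eta^+)\bigr)
=\sum_{1\le|\gamma|\le n}\ \sum_{\eta\ge\gamma,\ |\eta|\le n}w(\eta)\,\delta_\gamma(\eta^+).
\end{equation}
We show that each inner sum on the right is nonnegative.

Fix $\gamma$, and apply \eqref{eq:transfer} with $S=\gamma^-$ and $e$ the last edge of $\gamma$. It shows that $\delta_\gamma(y)\le0$ for $y\notin\gamma$. It also gives
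\[
\sum_yh(y)\delta_\gamma(y)
=1-\frac1{\En(h)}\sum_{uv}c(uv)\bigl(h(u)+h(v)\bigr)\bigl(h(u)-h(v)\bigr)^2
=1-\frac{\En(h^2,h)}{\En(h)}=0 .
\]
The last equality holds because $h^2-h$ vanishes on $\gamma$ and $h$ is harmonic off $\gamma$.

By \eqref{eq:wilson}, the path in $t$ from $x$ to $y$ begins with $\gamma$ with probability $w(\gamma)h(y)$. Hence
\[
\sum_{\eta\ge\gamma}w(\eta)\delta_\gamma(\eta^+)=w(\gamma)\sum_yh(y)\delta_\gamma(y)=0 .
\]
The inner sum in \eqref{eq:telescope} omits from this only the terms with $|\eta|>n$. For these terms $\eta^+\notin\gamma$, so they are nonpositive.
\end{proof}

Now return to the FUSF. We have $s_n=\sum_{|\gamma|=n}w(\gamma)\geq1$. By \eqref{eq:negative} and transitivity, $s_{n+k}\le s_ns_k$. Therefore $\mu=\lim_n s_n^{1/n}$ exists, $\mu\geq1$, and
\begin{equation}\label{eq:fekete}
s_n\ge\mu^n\quad\text{for all }n.
\end{equation}

\begin{corollary}\label{cor:moore}
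For every $n$ we have $\EE|B_{T_x}(x,n)|\ge1+\bar d\sum_{k=0}^{n-1}(\bar d-1)^k$. In particular $\mu\ge\bar d-1$.
\end{corollary}

\begin{proof}
Put $v_n=\EE|B_{T_x}(x,n)|$. In any tree $t$, the degrees of the vertices of $B_t(x,n)$ sum to $|B_t(x,n)|+|B_t(x,n+1)|-2$. Apply Proposition \ref{prop:moore} to $G_j$ and let $j\to\infty$. Only finitely many edges are involved, and $d(y)\to\bar d$ for each $y$. We obtain $v_{n+1}\ge(\bar d-1)v_n+2$. Since $v_0=1$, induction gives the first claim. The second follows from $v_n^{1/n}\to\mu$.
\end{proof}

\subsection{From expected growth to the branching number}

The next proof combines a weighted form of Furstenberg's argument for subperiodic trees with Lyons' second moment method for quasi-independent percolation; see \cite[Sections 3.3 and 5.3]{LP}.

\begin{proposition}\label{prop:percolation}
Let $\F_p$ be obtained by keeping each edge of $\F$ independently with probability $p$. If $p\mu>1$, then $x$ lies in an infinite component of $\F_p$ with probability at least $1-(p\mu)^{-1}$.
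\end{proposition}

\begin{proof}
Fix $n\ge1$. Let $\Pi$ be a set of paths with lengths in $[1,n]$ such that every path of length $n$ has an initial segment in $\Pi$. Put $\theta=\sum_{\gamma\in\Pi}\mu^{-|\gamma|}w(\gamma)$ and $b_j=\mu^{-j}s_j$. For $j\ge n$, \eqref{eq:negative} and transitivity give
\[
b_j\le\sum_{\gamma\in\Pi}\mu^{-|\gamma|}w(\gamma)\,b_{j-|\gamma|}\le\theta\max_{j-n\le i<j}b_i .
\]
If $\theta<1$, then $b_j\to0$, contrary to \eqref{eq:fekete}. So $\theta\ge1$.

Apply the max-flow min-cut theorem to the finite tree of paths of length at most $n$, giving capacity $\mu^{-|\gamma|}w(\gamma)$ to the edge leading to $\gamma$. It yields a probability measure $\nu$ on paths of length $n$ such that
\[
\nu[\gamma]:=\nu\{\eta:\eta\ge\gamma\}\le\mu^{-|\gamma|}w(\gamma)\qquad(|\gamma|\le n).
\]
The variable
\[
Z=\sum_{|\eta|=n}\frac{\nu(\eta)}{p^nw(\eta)}\one_{\{\eta\subset\F_p\}}
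\]
has mean one. Let $\gamma$ be the longest common initial segment of $\eta$ and $\eta'$. If these paths meet again, their union contains a cycle and $w(\eta\cup\eta')=0$. Otherwise \eqref{eq:negative} gives $w(\eta\cup\eta')\le w(\eta)w(\eta')/w(\gamma)$. Thus
\[
\EE[Z^2]\le\sum_{k=0}^n\sum_{|\gamma|=k}\frac{\nu[\gamma]^2}{p^kw(\gamma)}\le\sum_{k=0}^{\infty}(p\mu)^{-k}.
\]
By the Cauchy--Schwarz inequality, $\PP[Z>0]\ge1-(p\mu)^{-1}$. Let $n\to\infty$.
\end{proof}

\section{Robust properties and the number of trees}\label{sec:robust}

A \notion{piece} of a tree is a component that remains after finitely many edges are deleted. We adapt a notion from \cite{HPS}.

\begin{definition}
A \notion{robust property} is a $\Gamma$-invariant Borel set $\A$ of finite or infinite subtrees of $G$ such that, for every subtree $T$ and every edge $e$ of $T$, we have $T\in\A$ if and only if some component of $T\setminus e$ is in $\A$. Let $N_\A(T)$ be the supremum, over finite edge sets $A$, of the number of components of $T\setminus A$ that are in $\A$.
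\end{definition}

Note that $N_\A(T)>0$ if and only if $T\in\A$. Also $N_\A$ is \notion{additive}: when an edge is deleted from a tree, its value on the tree is the sum of its values on the two pieces.

By (F1), the FUSF is almost surely connected or almost surely disconnected. The main result of this section concerns the second case.

\begin{theorem}\label{thm:robust}
Let $G$ be transitive. Suppose that $\FUSF\ne\WUSF$ and that the $\FUSF$ is disconnected. For every robust property $\A$, either almost surely $N_\A(T_x)=0$ for all $x$, or almost surely $N_\A(T_x)=\infty$ for all $x$.
\end{theorem}

\subsection{Moving the root}

For a spanning tree $t$ of $G_n$ and distinct vertices $u,o$ of $G_n$, let $\arr_o(u)$ be the vertex after $u$ on the path in $t$ from $u$ to $o$. For all other pairs $u\neq o$, let $\arr_o(u)$ be a fixed neighbor of $u$. The array $\arr=(\arr_o(u))_{u\ne o}$ lies in a countable product of finite sets. From now on $\arr$ denotes a subsequential limit in law of these arrays, with $t$ the uniform spanning tree of $G_n$. We do not need this limit to be unique or invariant.

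Any relation among finitely many coordinates that holds for all spanning trees of all large $G_n$ holds almost surely for $\arr$. In particular:
\begin{enumerate}
\item[(A1)] The edges $uv$ with $\arr_v(u)=v$ form a sample $\F$ of the FUSF. For each $o$, the map sending $u$ to the edge $\{u,\arr_o(u)\}$ is a bijection from $V\setminus\{o\}$ onto the edges of $\F$.
\item[(A2)] If $v\in T_u\setminus\{u\}$, then $\arr_v(u)$ is the first step of the path in $\F$ from $u$ to $v$. If $v\in T_o$ and $u\notin T_o$, then $\arr_v(u)=\arr_o(u)$.
\end{enumerate}
For $u\neq o$, the \notion{past} $\past_o(u)$ is the component of $u$ after the edge $\{u,\arr_o(u)\}$ is deleted from $\F$. By (A1), it consists of the vertices whose orbit under $\arr_o$ contains $u$. The \notion{shadow} of $u$ is
\[
\Sh_o(u)=\{u\}\cup\{v\ne u:\arr_v(u)\ne\arr_o(u)\}.
\]
In a finite tree the past and the shadow have the same vertices. In the limit, (A2) shows that $\Sh_o(u)\cap T_u$ is the vertex set of $\past_o(u)$, but the shadow may also contain other trees.

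For neighbors $x,y$, the \notion{update} $R_{yx}$ deletes the edge $\{x,\arr_y(x)\}$ from a spanning tree and inserts the edge $xy$. With $A=\Sh_y(x)$, the new array is
\[
(R_{yx}\arr)_o(u)=
\begin{cases}
\arr_o(u)&\text{if $u,o\in A$ or $u,o\notin A$,}\\
\arr_x(u)&\text{if $u\in A$ and $o\notin A$ (read $y$ when $u=x$),}\\
\arr_y(u)&\text{if $u\notin A$ and $o\in A$ (read $x$ when $u=y$).}
\end{cases}
\]
This formula defines a continuous map on the whole product space. The following lemma is a version of the update tolerance of \cite{H16,HN}.

\begin{lemma}\label{lem:update}
Fix $x$, and choose $y$ with law $P(x,\cdot)$ independently of $\arr$. Then $R_{yx}\arr$ has the law of $\arr$. Hence, for each fixed neighbor $y$ of $x$, the law of $R_{yx}\arr$ is absolutely continuous with respect to that of $\arr$.
\end{lemma}

\begin{proof}
By continuity it suffices to work in a large $G_n$. Fix a spanning tree $t$. The pairs $(y,t')$ with $R_{yx}t'=t$ are indexed by the neighbors $z$ of $x$: the vertex $y$ is the first step in $t$ from $x$ toward $z$, and $t'=(t\setminus xy)\cup xz$. This pair has probability
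\[
P(x,y)\,\frac{c(xz)}{c(xy)}\,\PP[t]=P(x,z)\,\PP[t].
\]
Summing over $z$ gives $\PP[t]$.
\end{proof}

Let $\pi=(x_0,\dots,x_k)$ be a self-avoiding path in $G$ from $o=x_0$ to $u=x_k$. Put
\[
\arr^\pi=R_{x_{k-1}x_k}\cdots R_{x_0x_1}\arr ,
\]
and let $T^\pi$ be the tree of $u$ in the forest of $\arr^\pi$. By Lemma \ref{lem:update}, every almost sure statement about $\arr$ also holds for $\arr^\pi$.

The update $R_{yx}$ turns the arrows toward $y$ into the arrows toward $x$ by removing the arrow at $x$ and adding an arrow from $y$ to $x$. So $\arr^\pi_u$ follows $\pi$ on $\pi$ and agrees with $\arr_o$ off $\pi$. Let $K_i$ be the subtree of $\F$ formed by the vertices whose orbit under $\arr_o$ first meets $\pi$ at $x_i$. We obtain the following description.
\begin{enumerate}
\item[(A3)] The tree $T^\pi$ consists of the disjoint trees $K_0,\dots,K_k$ joined by the edges of $\pi$. The tree $T_o$ splits into the pieces $K_i$ with $x_i\in T_o$. If $u\notin T_o$, then $\past_o(u)$ splits into the pieces $K_i$ with $x_i\in\past_o(u)$.
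\end{enumerate}
We also need to know what happens to shadows when $u\neq o$.
\begin{enumerate}
\item[(A4)] If $v\in\Sh_o(u)\setminus\pi$, there is $i$ with $x_i\in\Sh_o(u)$ and $\arr^\pi_v(x_i)\notin\pi$.
\end{enumerate}
For fixed $v$ this involves finitely many coordinates, so it suffices to check it in a finite tree. There the path from $v$ to $o$ passes through $u$. Let $x_i$ be its first vertex on $\pi$. Then $x_i\in\Sh_o(u)$, and the segment from $v$ to $x_i$ survives all the updates. Hence $\arr^\pi_v(x_i)$ is the vertex before $x_i$ on that segment, which is not on $\pi$.

\begin{lemma}\label{lem:monotone}
Let $\Phi$ be a Borel function from subtrees of $G$ to $[0,\infty]$ that is either additive or an increasing function of the vertex set. Suppose that the law of $\Phi(T_x)$ does not depend on $x$. Then almost surely $\Phi(T^\pi)=\Phi(T_o)$ for every $o$ and every self-avoiding path $\pi$ starting at $o$.
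\end{lemma}

\begin{proof}
By (A3), $\Phi(T^{(y,x)})\ge\Phi(T_y)$ for all neighbors $x,y$. Put $\Phi^*=\arctan\Phi$. Lemma \ref{lem:update} gives
\[
\EE\,\Phi^*(T_x)=\sum_yP(x,y)\,\EE\,\Phi^*(T^{(y,x)})\ge\sum_yP(x,y)\,\EE\,\Phi^*(T_y)=\EE\,\Phi^*(T_x).
\]
So $\Phi(T^{(y,x)})=\Phi(T_y)$ almost surely. By absolute continuity, this equality can be applied at each step of $\pi$.
\end{proof}

\subsection{Null sets}

We use a variant of the cluster frequencies of Lyons and Schramm \cite{LS}. Let $C_n=\frac1n\sum_{j<n}P^j$. The functions $(\F,x,z)\mapsto C_n(z,T_x)$ are bounded in $L^2$ of the product of $\PP$ with a fully supported probability measure on $V^2$. By weak compactness and Mazur's lemma, and after passing to a subsequence, there are deterministic convex combinations $Q_k$ of $\{C_n:n\ge k\}$ such that, almost surely,
\[
\varphi_T(z):=\lim_{k\to\infty}Q_k(z,T)
\]
exists for every tree $T$ of $\F$ and every $z\in V$.

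Call $A\subset V$ \notion{null} if $Q_k(z,A)\to0$ for all $z$. This notion is $\Gamma$-invariant. Subsets and finite unions of null sets are null, and $V$ is not null.

\begin{lemma}\label{lem:null}
Almost surely, for every $o$ and every self-avoiding path $\pi$ starting at $o$, the set $V(T^\pi)\setminus V(T_o)$ is null. In particular, $\past_o(u)$ is null whenever $u\notin T_o$.
\end{lemma}

\begin{proof}
Since $|PQ_k(z,A)-Q_k(z,A)|\le1/k$, each $\varphi_T$ is harmonic. Put $q(z)=\sum_T\varphi_T(z)^2$, summing over the trees of $\F$. By Fatou's lemma $q\le1$, and by invariance $\EE\,q(z)$ does not depend on $z$. Therefore
\[
0=\EE[Pq(z)-q(z)]=\EE\sum_T\sum_yP(z,y)\bigl(\varphi_T(y)-\varphi_T(z)\bigr)^2 .
\]
So each $\varphi_T$ is constant.

Fix $z$ and let $\Phi(T)=\limsup_kQ_k(z,T)$, an increasing function of the vertex set. The law of $\Phi(T_x)=\varphi_{T_x}(x)$ does not depend on $x$. By Lemma \ref{lem:monotone}, $\limsup_kQ_k(z,T^\pi)=\lim_kQ_k(z,T_o)$. Both claims now follow from (A3).
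\end{proof}

\subsection{Proofs of Theorems \ref{thm:robust}, \ref{thm:branching} and \ref{thm:number}}

The hypothesis $\FUSF\neq\WUSF$ enters through the following proposition.

\begin{proposition}\label{prop:key}
Suppose that $\FUSF\ne\WUSF$ and that the $\FUSF$ is disconnected. Let $\A$ be a robust property such that, almost surely,
\begin{equation}\label{eq:nopast}
\past_o(u)\notin\A\quad\text{for all $o$ and all $u\notin T_o$.}
\end{equation}
Then almost surely no tree of $\F$ is in $\A$.
\end{proposition}

\begin{proof}
Suppose not. By ergodicity, almost surely some tree is in $\A$. Fix a vertex $u$. We first show that almost surely $\Sh_o(u)$ is null for some $o\ne u$.

\textbf{Case one: $T_u\in\A$.} Choose $o\notin T_u$, and suppose that $v\in\Sh_o(u)\setminus T_u$. Since $\arr_v(u)\neq\arr_o(u)$, deleting $\{u,\arr_o(u)\}$ splits $T_u$ into $\past_o(u)$ and a piece of $\past_v(u)$. By \eqref{eq:nopast} neither is in $\A$, which contradicts robustness. So $\Sh_o(u)$ is the vertex set of $\past_o(u)$, and it is null by Lemma \ref{lem:null}.

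\textbf{Case two: $T_u\notin\A$.} Choose $o$ with $T_o\in\A$, and a self-avoiding path $\pi=(x_0,\dots,x_k)$ from $o$ to $u$. By (A2), $\Sh_o(u)$ is disjoint from $T_o$. By Lemma \ref{lem:null} it is thus enough to show that $\Sh_o(u)\subset T^\pi$.

Suppose that $v\in\Sh_o(u)\setminus T^\pi$, and take $i$ as in (A4). Then $x_i\notin T_o$, so by (A3) there is $j\ne i$ with $K_j\in\A$. The edge $\{x_i,\arr^\pi_v(x_i)\}$ of $T^\pi$ is not on $\pi$, so it lies in $K_i$. After this edge is deleted, the component of $x_i$ still has $K_j$ as a piece, and hence is in $\A$. But this component is the past $\past_v(x_i)$ for the array $\arr^\pi$, and $v\notin T^\pi$. This contradicts \eqref{eq:nopast} for $\arr^\pi$.

We now deduce that $\bar d=2$. Let $o$ be the first vertex, in a fixed enumeration of $V\setminus\{u\}$, for which $\Sh_o(u)$ is null. Fix a neighbor $y$ of $u$. Define $f(u)=0$ and $f(v)=\PP[\arr_v(u)=y]$ for $v\ne u$. Since $\arr_v(u)=\arr_o(u)$ for all $v$ outside a null set, bounded convergence gives
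\begin{equation}\label{eq:constant}
\lim_{k\to\infty}Q_kf(z)=\kappa:=\PP[\arr_o(u)=y]\qquad\text{for every }z.
\end{equation}
Apply \eqref{eq:kirchhoff} and \eqref{eq:wilson} in $G_n$, with $S=\{u\}$ and $e=uy$. They show that the finite-volume version of $f$ is $c(uy)h/\En(h)$, which is $c(uy)$ times the voltage of a unit current from $y$ to $u$. In the limit,
\[
f-Pf=P(u,y)(\one_y-\one_u).
\]
By (F2) the network is transient, so $g=\sum_{n\geq0}P^n$ is finite. Summing the last identity gives
\[
f-\lim_{n\to\infty}P^nf=P(u,y)\bigl(g(\cdot,y)-g(\cdot,u)\bigr).
\]
By \eqref{eq:constant}, the limit on the left is the constant $\kappa$. The function $g$ is symmetric and constant on the diagonal, so
\[
\PP[uy\in\F]=f(y)-f(u)=2P(u,y)\bigl(g(u,u)-g(y,u)\bigr).
\]
Sum over $y$ and use $\sum_yP(u,y)g(y,u)=g(u,u)-1$. We get $\bar d=2$, contradicting (F2).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:robust}]
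Write $N=N_\A$. If $u\notin T_o$ and $\pi$ is a self-avoiding path from $o$ to $u$, then Lemma \ref{lem:monotone} and (A3) give
\[
N(T_o)=N(T^\pi)\ge N(T_o)+N(\past_o(u)).
\]
Hence, almost surely,
\begin{equation}\label{eq:finiteN}
\past_o(u)\notin\A\quad\text{whenever $N(T_o)<\infty$ and $u\notin T_o$.}
\end{equation}
Suppose that the second alternative of the theorem fails. By ergodicity, almost surely $N(T_o)<\infty$ for some $o$. Let $T$ be any other tree. By (A1) and \eqref{eq:finiteN}, every edge of $T$ has a side that is not in $\A$. Two disjoint pieces of $T$ in $\A$ would be separated by an edge with both sides in $\A$, so $N(T)\le1$. Thus $N$ is finite on all trees. Now \eqref{eq:finiteN} becomes \eqref{eq:nopast}, and Proposition \ref{prop:key} gives the first alternative.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:branching}]
By Markov's inequality and the Borel--Cantelli lemma,
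\[
\limsup_n|B_{T_x}(x,n)|^{1/n}\le\mu\quad\text{almost surely.}
\]
If $\FUSF=\WUSF$, then $\mu=1$. Indeed, otherwise Proposition \ref{prop:percolation} and (F4) would make $T_x$ transient with positive probability, contrary to (F3). The theorem follows from (F2) and (F4) in this case.

If $\FUSF\ne\WUSF$, then $\mu\ge\bar d-1>1$ by Corollary \ref{cor:moore} and (F2). Fix $p\in(1/\mu,1)$. Let $\A$ be the set of subtrees on which Bernoulli$(p)$ percolation has an infinite cluster with positive probability. This is a robust property, and $\PP[T_x\in\A]>0$ by Proposition \ref{prop:percolation}. So almost surely all trees are in $\A$, by ergodicity if the forest is connected and by Theorem \ref{thm:robust} if it is not. Letting $p\downarrow1/\mu$ gives $\br(T_x)\ge\mu$, and (F4) completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:number}]
The case $\FUSF=\WUSF$ was noted after \eqref{eq:wired}. Assume that $\FUSF\ne\WUSF$ and that the forest is disconnected. Being non-null is a robust property, and it satisfies \eqref{eq:nopast} by Lemma \ref{lem:null}. By Proposition \ref{prop:key}, all trees are null. Since $V$ is not null, there are infinitely many trees. Finally, $\sum_yQ_k(x,y)\PP[y\in T_x]=\EE\,Q_k(x,T_x)\to0$.
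\end{proof}

\section{Weights and indistinguishability}\label{sec:weights}

In this section $(G,\Gamma)$ is a nonunimodular transitive pair. We show that when the forest is disconnected and its trees are heavy, every invariant property agrees almost surely with a robust one. As in \cite{LS,Tang19}, the tool is a transient stationary random walk on the trees. The use of mass transport inside a slab follows Tim\'ar \cite{Timar06}.

\subsection{Slabs and a random walk on the trees}

A \notion{slab} of width $\ell$ is a set $L_s=\{v:s\le\log m(v)<s+\ell\}$. Call a tree \notion{thick} if it has infinitely many vertices in some slab. This is a robust property, and thick trees are heavy.

\begin{lemma}\label{lem:thick}
Almost surely every heavy tree of $\F$ is thick.
\end{lemma}

\begin{proof}
In a tree that is not thick, group the vertices into levels according to the value of $m$. Each level is finite, and each slab contains finitely many levels. Let $W_k$ be the total weight of the $k$-th level of $T_x$ above that of $x$, with $W_k=0$ if there is no such level.

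Let every vertex of such a tree spread a unit mass equally over the $k$-th level below it, if that level exists. The TMTP gives $\EE[W_k/W_0;\,T_x\text{ not thick}]\le1$. If there are infinitely many levels above $x$, then $W_k\to\infty$. So by Fatou's lemma, every tree that is not thick has a top level.

Now let every vertex of such a tree spread a unit mass equally over the top level. The TMTP gives
\[
\EE[m(T_x)/W_0;\ T_x\text{ is not thick and $x$ is in its top level}]\le1 .
\]
Hence these trees are light.
\end{proof}

Let $D$ be the degree of $G$. On a subtree $T$, let $(Y_n)$ be the Markov chain that moves from $u$ to each $T$-neighbor $v$ with probability $q_T(u,v)=D^{-1}\min\{1,\Delta(u,v)\}$, and otherwise stays at $u$. It satisfies $q_T(v,u)\Delta(u,v)=q_T(u,v)$.

Run the chain on $T_x$ from $Y_0=x$. For every nonnegative $\Gamma$-invariant function $h$ of a rooted subtree, the TMTP gives
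\begin{equation}\label{eq:stationary}
\EE\,h(T_x,Y_1)=\EE\Big[h(T_x,x)\sum_{y\in T_x}q_{T_x}(y,x)\Delta(x,y)\Big]=\EE\,h(T_x,x).
\end{equation}
By the Markov property, every such sequence $(h(T_x,Y_n))_{n\ge0}$ is therefore stationary.

\begin{lemma}\label{lem:transient}
If the $\FUSF$ is disconnected and all its trees are heavy, then almost surely the chain $(Y_n)$ is transient on every tree.
\end{lemma}

\begin{proof}
By \eqref{eq:wired}, $\FUSF\ne\WUSF$. By Lemma \ref{lem:thick} and Theorem \ref{thm:robust}, every tree $T$ has three disjoint thick pieces. So removing the vertices of a large finite subtree leaves at least three thick components. Choose a vertex in each of three of them, and let $z$ be the median of these vertices. Then $T\setminus z$ has at least three thick components.

Fix a width $\ell$, and give the pair $(s,\F)$ the measure $\mathbb M=e^s\,ds\otimes\PP$. Let $f(x,y,L_s,\F)\ge0$ be $\Gamma$-invariant and vanish unless $x,y\in L_s$. Each element of $\Gamma$ multiplies $m$ by a constant and shifts $s$ by its logarithm. Hence $m(x)^{-1}\int f(x,y,\cdot)\,d\mathbb M$ is diagonally invariant, and \eqref{eq:TMTP} becomes
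\begin{equation}\label{eq:slab}
\int\sum_yf(x,y,\cdot)\,d\mathbb M=\int\sum_yf(y,x,\cdot)\,d\mathbb M .
\end{equation}
Note that $\mathbb M[x\in L_s]<\infty$.

Let $Z$ be the set of $z\in L_s$ such that the chain on $T_z$ is recurrent and at least three components of $T_z\setminus z$ meet $L_s$ in infinite sets. If the lemma fails, then $0<\mathbb M[x\in Z]<\infty$ for $\ell$ large enough.

For $\mathbb M$-almost every $(s,\F)$ and every $z\in Z$, each of these components contains a vertex of $Z$. To see this, let every $v\in L_s$ send a unit mass to the nearest vertex of $Z$ in the metric of $T_v$, if that vertex exists and is unique. A component with no vertex of $Z$ would send infinite mass to $z$, and \eqref{eq:slab} excludes this.

Let $J$ be uniform on $\{1,\dots,n\}$ and independent of the chain. Let $\mathbf P_v$ denote the law of $(Y,J)$ when the chain starts at $v$, given $\F$. Let each $z'\in Z$ send to each $z\in Z$ the mass
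\[
\mathbf P_{z'}[\text{$z$ is the first vertex of $Z$ after $z'$ on the path in $T_{z'}$ from $z'$ to $Y_J$}].
\]
Each vertex of $Z$ sends mass at most one. Given $z\in Z$, take three components $H_1,H_2,H_3$ of $T_z\setminus z$ that meet $Z$, and let $z_i\in Z\cap H_i$ be closest to $z$. The mass received by $z$ is at least $\sum_i\mathbf P_{z_i}[Y_J\notin H_i]$. By recurrence, the chain from $z_i$ hits $z$ in finite time. So, as $n\to\infty$,
\[
\sum_{i=1}^3\mathbf P_{z_i}[Y_J\notin H_i]=\sum_{i=1}^3\mathbf P_{z}[Y_J\notin H_i]+o(1)\ge2+o(1).
\]
Fatou's lemma and \eqref{eq:slab} give $\mathbb M[x\in Z]\ge2\,\mathbb M[x\in Z]$, a contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{thm:weights}}

If $\FUSF=\WUSF$, all trees are light. If the FUSF is connected, its only tree is heavy. In the remaining case Theorem \ref{thm:robust} applies to the robust property of being heavy. So either almost surely all trees are light, or almost surely all are heavy.

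\textbf{Light trees.} The invariant function $\Psi(T)=m(T)/\max_{v\in T}m(v)$ is finite on light trees. If the trees were indistinguishable, then by ergodicity $\Psi$ would take one deterministic value on all trees of $\F$. By Lemma \ref{lem:update}, it would take the same value on every $T^\pi$.

The forest is disconnected, so there are neighbors $x,y$ such that, with positive probability, $x\notin T_y$ and $\max_{T_x}m\le\max_{T_y}m$. On this event $T^{(y,x)}$ consists of $T_y$ and $\past_y(x)$ joined by an edge. It has the same maximal vertex weight as $T_y$ and a larger total weight. Thus $\Psi(T^{(y,x)})>\Psi(T_y)$, and the trees are not indistinguishable.

\textbf{Heavy trees.} Here $\FUSF\neq\WUSF$, and we may assume that the forest is disconnected. Let $\B$ be an invariant Borel set of subtrees. For a subtree $T$ and $u\in T$, put
\[
g_k(T,u)=\PP\bigl[T_u\in\B\bigm|B_{T_u}(u,r_k)=B_T(u,r_k)\bigr].
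\]
Here the balls are regarded as subgraphs of $G$, and $g_k=0$ if the condition has probability zero. The functions $g_k$ are invariant. By martingale convergence, the radii $r_k$ can be chosen so that $\EE|g_k(T_x,x)-\one_\B(T_x)|\le2^{-k}$.

For the chain on $T$, write $\bar g_k=\lim_n\frac1n\sum_{j<n}g_k(T,Y_j)$ when the limit exists. For $T=T_x$ it exists almost surely, by \eqref{eq:stationary} and the ergodic theorem, and $\EE|\bar g_k-\one_\B(T_x)|\le2^{-k}$. Hence
\begin{equation}\label{eq:readoff}
\bar g_k\longrightarrow\one_\B(T_x)\quad\text{almost surely.}
\end{equation}

Let $\Lambda_T$ be the event that the chain on $T$ visits each vertex finitely often, that all $\bar g_k$ exist, and that $\bar g_k\to1$. Let $\A$ be the set of subtrees $T$ for which $\Lambda_T$ has positive probability. The starting vertex does not matter, because $\Lambda_T$ is invariant under time shifts and the chain is irreducible.

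We check that $\A$ is robust. Let $T_1,T_2$ be the components of $T\setminus e$. By the Markov property, $T\in\A$ if and only if, from some starting vertex, with positive probability $\Lambda_T$ occurs and the chain never visits an endpoint of $e$. The same holds for $T_1$ and $T_2$. Away from the endpoints of $e$, the chains on $T$ and $T_i$ have the same transition probabilities. Along a trajectory in $T_i$ that visits each vertex finitely often, for each $k$ we have $g_k(T,Y_j)=g_k(T_i,Y_j)$ for all large $j$. Thus $T\in\A$ if and only if $T_1\in\A$ or $T_2\in\A$.

By Lemma \ref{lem:transient} and \eqref{eq:readoff}, almost surely a tree of $\F$ is in $\A$ if and only if it is in $\B$. By Theorem \ref{thm:robust}, either all of the trees or none of them are in $\A$. \qed

\section{FUSF on free products with an edge}\label{sec:free}

Let $(G_0,\Gamma_0)$ be a nonunimodular transitive pair. The free product $G=G_0*\mathbb Z_2$ consists of copies of $G_0$ joined in a tree-like way by bridges, with one bridge at each vertex. Let $\Gamma$ be the group of automorphisms that map copies to copies through elements of $\Gamma_0$. It is closed and transitive. Its modular function agrees with that of $\Gamma_0$ inside each copy and equals $1$ across bridges \cite[Observation 6.2]{Tang}.

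The FUSF of $G$ consists of all bridges and an independent FUSF in each copy. Its expected degree is at least $3$, so $\FUSF\ne\WUSF$ on $G$.

\begin{proposition}\label{prop:freeproduct}
Let $\tau(x,y)$ be the probability that $x$ and $y$ are in the same tree of the $\FUSF$ of $G_0$, and put
\[
\chi=\sum_{y\in V(G_0)}\tau(x,y)\,\Delta(x,y)^{1/2}\in(1,\infty].
\]
The trees of the $\FUSF$ of $G_0*\mathbb Z_2$ are almost surely all heavy if $\chi>2$, and almost surely all light if $\chi\le2$.
\end{proposition}

\begin{proof}
We use the branching random walk of \cite[Section 6]{Tang}. Deleting the bridge at $x$ splits $T_x$ into two halves with the same law up to an automorphism in $\Gamma$. Consider the half containing $x$, and take $x$ as the initial particle. For a particle $u$, take every vertex $y\neq u$ of the tree of $u$ within its copy of $G_0$, and declare the other end of the bridge at $y$ to be a child of $u$. Give $u$ the position $X(u)=\log\Delta(x,u)$. The half-tree is thick if and only if some bounded interval contains infinitely many particles.

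The displacements of the children of a particle have intensity $e^{-r/2}\sigma(dr)$, where
\[
\sigma=\sum_{y\in V(G_0)\setminus\{x\}}\tau(x,y)\Delta(x,y)^{1/2}\,\delta_{\log\Delta(x,y)} .
\]
This measure has mass $M=\chi-1$ and is symmetric by the TMTP. It is not concentrated at $0$, because $\tau>0$ and $\Gamma_0$ is nonunimodular.

Suppose that $M>1$. Keep only the children coming from vertices $y$ within distance $R$ of their parent in $G_0$. For large $R$, the corresponding measure $\sigma_R$ is symmetric, finitely supported, and of mass $M_R>1$. The mean number of remaining particles of generation $2n$ at position $0$ is
\[
\sigma_R^{*2n}(\{0\})=\sum_r\sigma_R^{*n}(\{r\})^2\ge M_R^{2n}\big/|\operatorname{supp}\sigma_R^{*n}| .
\]
The support grows at most polynomially, so this mean exceeds one for some $n$. We obtain a supercritical Galton--Watson process of particles at position $0$. Hence $T_x$ is heavy with positive probability, and Theorem \ref{thm:weights} shows that all trees are heavy.

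Suppose that $M\le1$. The sum of $e^{X(u)/2}$ over generation $n$ is a nonnegative supermartingale, so the positions are almost surely bounded above. Fix $b>0$, and count the particles in $[-b,b]$ that have no ancestor above $b$. The mean of this count is at most $e^{b/2}$ times the expected number of visits to $[-b,b]$ made by the random walk with step law $\sigma/M$ before it first exceeds $b$. This expectation is finite: from any point of $[-b,b]$, the walk exceeds $b$ within a fixed number of steps with probability bounded below. Since $b$ is arbitrary, $T_x$ is almost surely not thick. It is light by Lemma \ref{lem:thick}.
\end{proof}

\begin{remark}\label{rem:correction}
Let $G_0$ be the Diestel--Leader graph $DL(q,r)$ with $q>r\ge2$, on which $\FUSF=\WUSF$ \cite[Proposition 5.3]{Tang}. Each vertex has $q$ neighbors of relative weight $r/q$ and $r$ neighbors of relative weight $q/r$, so $\rho=2\sqrt{qr}/(q+r)$. For $(q,r)=(100,2)$ we have $\rho<0.28$, and \eqref{eq:wired} gives $\chi<2$. Thus all trees of the $\FUSF$ of $DL(100,2)*\mathbb Z_2$ are light.

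This contradicts the heaviness assertions for free products in \cite[Theorem 1.3 and Proposition 6.3]{Tang}. The cause is a sign. That proof applies Biggins' criterion to $\lambda(\alpha)=\EE\sum_ie^{-\alpha X_i}$ with $\EE\sum_iX_ie^{-\alpha X_i}$ in the role of $\lambda'(\alpha)$, whereas this expression equals $-\lambda'(\alpha)$. The results of \cite{Tang} used above do not depend on that step.
\end{remark}

We have not found a criterion that decides between the two alternatives of Theorem \ref{thm:weights} for a general nonunimodular transitive pair. This problem, posed in \cite[Remark 1.4]{Tang}, remains open.

\end{document}
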